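# Endomorphisms of Fano manifolds with Picard number one

Claude

*Autonomous unpublished manuscript*

The aim of this note is to establish the following result, over the complex numbers.

**Theorem.**— a) *A Fano manifold with Picard number $1$ which has an endomorphism of degree $>1$ is a projective space.*

b) *Let $X$ and $Y$ be Fano manifolds of dimension $n$ with Picard number $1$. If $X\not\cong\mathbf P^n$, the degrees of the morphisms $Y\to X$ are bounded.*

Assertion a) has been conjectured since the 1980s. Assertion b) answers Question 1.2 of [SZ1], which stems from a conjecture of Amerik [A].

Beauville [B] treated hypersurfaces of degree $\ge3$. Assertion a) was also known for homogeneous and almost homogeneous manifolds [PS, HN], for threefolds [A, ARV], and when the varieties of minimal rational tangents are linear [HM2, HN]. Kawakami and Totaro [KT] showed that a counterexample would satisfy Bott vanishing, which excludes many more manifolds, including all known fourfolds [W]. Its tangent bundle would be pseudo-effective [MZ], and [SZ2] gives a partial answer when that bundle is big.

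In Section 1 we reduce the theorem to a statement on rational curves, which is proved in Sections 2 to 6. Section 7 gives two further consequences.

## 1. Picard number one

A covering family of rational curves is *minimal* if its members through a general point form a proper variety. Every uniruled manifold carries such a family. The theorem follows from a result in which the Picard number plays no role.

**Proposition 1.**— *Let $Y$ be a Fano manifold, $X$ a projective manifold of the same dimension $n$, and $H$ an ample divisor on $X$. Assume that for each $\nu\ge1$ there is a finite morphism $f_\nu:Y\to X$ with $f_\nu^*H+\nu K_Y$ ample. Then, given a minimal family on $X$, some dense open subset of $X$ is a $\mathbf P^l$-bundle in which the general curve of the family is a line in a fibre.*

*Proof of the Theorem*: In b), a nonconstant morphism $f$ is finite, and $f^*H\equiv -qK_Y$ with $q^n(-K_Y)^n=\deg f\cdot H^n$. If the degrees are unbounded, Proposition 1 gives a projective bundle $X^\circ\to S$ with $X^\circ$ open in $X$. If $\dim S>0$, a divisor of $S$ yields a nonzero effective divisor of $X$ disjoint from a fibre, which is impossible in Picard number $1$. So $X=\mathbf P^n$. Applying b) to the iterates of an endomorphism gives a). ∎

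The proof of Proposition 1 starts from an idea of Lazarsfeld [L]: sections of $\Omega^1_X$ along a minimal rational curve pull back to sections of $\Omega^1_Y$ along its inverse image. Here these sections have small height. An auxiliary polynomial, as in Diophantine approximation, allows us to differentiate them with respect to the curve. We then propagate them along chains of curves, in the spirit of [HM1]. The resulting rational $1$-forms have too few poles to exist on a Fano manifold.

## 2. Minimal rational curves

Fix a minimal family on $X$, and let $x\in X$ be general. We use the following facts, for which see [Ar, §§2 and 4].

- The normalization $\mathbf P^1\to X$ of a general curve is an immersion, and $T_X$ pulls back to $\mathcal O(2)\oplus\mathcal O(1)^p\oplus\mathcal O^{n-1-p}$.
- The tangent directions of the curves through $x$ form a variety $\mathcal C_x\subset\mathbf P(T_xX)$ of dimension $p$. Its normalization is the normalized space of curves through $x$, which is smooth [Ke, HM3].
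- At the point defined by a general curve, the tangent space of $\mathcal C_x$ is the projectivized fibre of $\mathcal O(2)\oplus\mathcal O(1)^p$.
- If the general tangent spaces of a component of $\mathcal C_x$ have a common point, that component is a cone with smooth normalization, hence is linear.

The components of $\mathcal C_x$ are all linear or all nonlinear. *Until the end of Section 5 we assume that they are nonlinear*, and we seek a contradiction. In particular $p\ge1$.

Choose a smooth irreducible variety $\tilde B$, étale over the family, which parametrizes curves with the above splitting and over which the universal $\mathbf P^1$-bundle is trivial. The evaluation map $\tilde B\times\mathbf P^1\to X$ is smooth. It therefore factors into a smooth surjection $\tilde B\times\mathbf P^1\to X'$ with irreducible general fibre and an étale map $X'\to X$.

A *chain* of length $m$ is a sequence of $m$ triples $(b_i,\tau_i,\tau'_i)\in\tilde B\times\mathbf P^1\times\mathbf P^1$ such that $(b_i,\tau'_i)$ and $(b_{i+1},\tau_{i+1})$ have the same image $x_i\in X'$. We write $x_0,x_m$ for its ends. The chains form a smooth irreducible variety, and so do those starting at a general point $x$. The closure $Z(x)$ of the set of their ends is thus irreducible, and independent of $m$ for $m$ large.

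For general $y\in Z(x)$, concatenation gives $Z(y)\subset Z(x)$, and the dimensions are equal. So the $Z(x)$ are the general fibres of a rational map from $X'$ (compare [Ko, IV.4]). This map contracts our curves, so it becomes a morphism after shrinking $\tilde B$ and $X'$.

Let $F$ be a very general fibre, of dimension $l\ge2$. Let $B\subset\tilde B$ parametrize the curves $C$ contained in $F$, and let $V_m$ be the variety of their chains. Then:

(i) The map $e:B\times\mathbf P^1\to F$ is smooth with irreducible general fibre. For $m$ large, $(x_0,x_m):V_m\to F\times F$ is dominant.

(ii) For each $f_\nu$, the fibre product $F\times_XY$ is smooth, its canonical bundle is the pull-back of $K_Y$, and none of its components maps into the ramification locus of $f_\nu$.

For (ii), note that $F\times_XY$ is a general fibre of a morphism defined on $X'\times_XY$, which is étale over $Y$.

Put $k=\mathbf C(B)$ and $E=\mathbf C(F)$, and let $t$ be the coordinate on $\mathbf P^1$. By (i), $E$ is algebraically closed in $k(t)$.

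The tangent space of $\tilde B$ at a curve is the space of sections of its normal bundle $\mathcal O(1)^p\oplus\mathcal O^{n-1-p}$. The sections of $\mathcal O(1)^p$ are tangent to $B$, since they are spanned by deformations fixing a point. On the generic curve, take a basis $u_1,\dots,u_p$ of the sections vanishing at $\infty$, and let $v_i$ be the product of the section $u_i$ by the coordinate of $\mathbf P^1$. We regard $u_i$ and $v_i$ as derivations of $k$. The section $v_i-\tau u_i$ vanishes at $\tau$, so the derivations of $k(t)$ over $E$ have a basis of the form
$$\partial_i=v_i-t\,u_i+a_i\frac{\partial}{\partial t},\qquad a_i\in k(t),\quad 1\le i\le p .$$

We shall use two elementary facts about a field $\Omega$ with a set of derivations, whose field of constants is $\Omega_0$. Horizontal vectors which are independent over $\Omega_0$ are independent over $\Omega$. An $\Omega$-subspace of $W\otimes_{\Omega_0}\Omega$ which is stable under the derivations comes from a subspace of $W$.

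**Lemma 1.**— a) *The $u_i$ and $v_i$ generate $\mathrm{Der}_{\mathbf C}(k)$ under brackets and $k$-linear combinations.*

b) *No proper subspace of $\Omega^1_X\otimes k(t)=(\Omega^1_X\otimes E)\otimes_Ek(t)$ contains $H^0(\mathbf P^1_k,e^*\Omega^1_X)$ and is stable under the $\partial_i$.*

*Proof*: a) Otherwise the Frobenius theorem gives a nonconstant holomorphic function, near a general point $b\in B$, killed by the $u_i$ and $v_i$. Near $(b,0)$ it is constant on the fibres of $e$, so it has the form $g\circ e$. Then $g(x_0)=g(x_m)$ for all chains close to the constant chain at $(b,0)$. By (i), $g$ is constant, a contradiction.

b) Such a subspace is defined over $E$. For general $x\in F$ we would get a nonzero vector of $T_xX$ lying in the fibre of $\mathcal O(2)\oplus\mathcal O(1)^p$ for every general curve of $B$ through $x$. A component of $\mathcal C_x$ would then be linear. ∎

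## 3. Heights

Let $\Lambda$ be an algebraic closure of $k(t)$. It contains the algebraic closures $\bar k$ and $\bar E$. The $\partial_i$ extend to $\Lambda$, and their common kernel is $\bar E$.

A finite extension $L$ of $k(t)$ is the function field of a smooth projective curve over $k$. For a divisor on this curve, let $\overline{\deg}$ denote its degree over $k$ divided by $[L:k(t)]$. The Weil height is
$$h(g_0:\dots:g_r)=\overline{\deg}\,\bigl(-\min_j\operatorname{div}g_j\bigr),\qquad h(g)=h(1:g).$$
It is independent of $L$, and has the following standard properties.

- We have $h(t)=1$, and $h=0$ on $\bar k$.
- The sum, product and quotient of $g$ and $g'$ have height at most $h(g)+h(g')$.
- A quotient of two $k$-linear combinations of the $g_j$, or a root of $\sum g_jT^j$, has height at most $h(g_0:\dots:g_r)\le\sum h(g_j)$.

Fix a smooth projective compactification $\bar F$ of $F$, with a very ample divisor $\Theta$.

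**Lemma 2.**— *There is a constant $\gamma_0$ such that $Z\cdot\Theta^{l-1}\le\gamma_0\,Z\cdot C$ for every effective divisor $Z$ on $\bar F$ whose linear system has no fixed component.*

*Proof*: The curves $C$ are free, so their chains can be smoothed [Ko, II.7]. By (i), two general points of $\bar F$ are joined by a map from $\mathbf P^1$ of class $mC$.

Let $Z'$ be the free part of $|Z|$ on a resolution of its base locus, and let $a>Z\cdot C$ be rational. The nef divisor $Z'+a\Theta$ has degree at most $\mu=ma(1+\Theta\cdot C)$ on the lifts of these curves. Hence an effective $\mathbf Q$-divisor equivalent to it has multiplicity at most $\mu$ at a fixed general point. The usual count of sections [Ko, V.2] gives
$$a^{l-1}Z\cdot\Theta^{l-1}\le(Z'+a\Theta)^l\le\mu^l.$$
Divide by $a^{l-1}$ and let $a$ tend to $Z\cdot C$. ∎

The next lemma says that little cancellation occurs in a linear combination of elements of $\bar E$ of small height.

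**Lemma 3.**— *Let $c_1,\dots,c_r\in\bar k$ be linearly independent over $\mathbf C$. There is a constant $\gamma$ such that, for all $g_1,\dots,g_r\in\bar E$,*
$$h\Bigl(\sum c_jg_j\Bigr)\ge\eta-\gamma\eta^2,\qquad\text{where }\eta=h(1:g_1:\dots:g_r).$$

*Proof*: We may assume $\eta>0$. Choose a smooth projective model $G$ of $E(g_1,\dots,g_r)$ with morphisms $\pi:G\to\bar F$ and $(z_0:\dots:z_r):G\to\mathbf P^r$, where $g_j=z_j/z_0$. Let $\delta=\deg\pi$, let $D$ be the pull-back of a hyperplane, and write $\Theta$ for $\pi^*\Theta$.

By (i), $(B\times\mathbf P^1)\times_{\bar F}G$ is smooth and irreducible. So for general $C$ the curve $\mathbf P^1\times_{\bar F}G$ is smooth, and $D$ has degree $\delta\eta$ on it. Lemma 2, applied to $\pi_*D$, gives $D\cdot\Theta^{l-1}\le\gamma_0\delta\eta$. By the Hodge index theorem on $G$,
$$D^2\cdot\Theta^{l-2}\le\frac{(D\cdot\Theta^{l-1})^2}{\Theta^l}\le\gamma_0^2\,\delta\eta^2.\tag{1}$$

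Let $B_1\to B$ be a finite cover with function field $k_1=k(c_1,\dots,c_r)$. Take a general point $b\in B_1$, with curve $C$. The field $k_1(t,g_1,\dots,g_r)$ determines a union $\Gamma$ of components of $\mathbf P^1\times_{\bar F}G$, of degree $\delta'\ge\delta/[k_1:k]$ over $\mathbf P^1$. Put $z=\sum_{j\geq1}c_j(b)z_j$. Computing the degree of $z/z_0$ on $\Gamma$ gives
$$\delta'\Bigl(\eta-h\bigl(\textstyle\sum c_jg_j\bigr)\Bigr)=\displaystyle\sum_{y\in\Gamma}\min(\operatorname{ord}_yz_0,\operatorname{ord}_yz).\tag{2}$$

Since the $c_j$ are independent and $b$ is general, the divisors of $z_0$ and $z$ on $G$ have no common component. Put $c=\Theta\cdot C$. The curve $C$ is cut out set-theoretically by members of $|c\Theta|$, and $\pi^{-1}(C)$ meets $\{z_0=0\}$ in a finite set. Thus $z_0$, $z$ and the pull-backs of $l-2$ general such members define a finite subscheme of $G$, of length $c^{l-2}D^2\cdot\Theta^{l-2}$.

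The map $\Gamma\to G$ is unramified, so each term of the sum in (2) is at most the length of this subscheme at the image of $y$. Each point of $G$ has at most $c$ preimages in $\Gamma$. The sum is therefore at most $c^{l-1}D^2\cdot\Theta^{l-2}$, and we conclude by (1). ∎

## 4. Functions of small height

We now bring in the maps $f_\nu$. For each $\nu$ choose a component $G_\nu$ of $F\times_XY$, and embed its function field $E_\nu$ in $\bar E$. Put $d_\nu=[E_\nu:E]$.

The curve $\Gamma_\nu=\mathbf P^1_k\times_FG_\nu$ is smooth and projective over $k$. Its function field is $L_\nu=E_\nu\otimes_Ek(t)\subset\Lambda$, of degree $d_\nu$ over $k(t)$. On this curve $\overline{\deg}\,f_\nu^*H=H\cdot C$. The hypothesis of Proposition 1 therefore shows that
$$\varepsilon_\nu:=\overline{\deg}\,(-K_Y)$$
is positive and tends to $0$. We often drop the index $\nu$.

Consider the sequences $s=(s_\nu)$ with $s_\nu\in L_\nu$, two of them being identified if they agree for large $\nu$. Those with $h(s_\nu)\to0$ form a $k$-algebra $\mathcal R$. Since $h(t)=1$, the bound for the height of a root shows that *the powers of $t$ are linearly independent over $\mathcal R$*. We may thus view $\mathcal R\otimes_kk(t)$ as a ring of sequences.

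Let $s\in\mathcal R$. A sequence of polynomials
$$P=\sum_{i=0}^I\sum_{j=1}^N(c_{ij}\otimes g_j)\,T^i\in(k\otimes_{\mathbf C}E_\nu)[T],\qquad g_1=1,$$
where all the data depend on $\nu$, is *admissible for $s$* if $h(g_1:\dots:g_N)+I\,h(s)\to0$. Then $P(s)\in\mathcal R$. The derivative $P'$ with respect to $T$ is again admissible. So is the polynomial $P^v$ obtained by applying a derivation $v$ of $k$ to the $c_{ij}$.

**Lemma 4.**— *For every $s\in\mathcal R$ there is an admissible $P$ such that $P(s)=0$ and $P'(s)$ is invertible in $\mathcal R$.*

*Proof*: Put $\alpha=(h(s)+1/\nu)^{1/(2l)}$ and $I=\lfloor\alpha^{-l}\rfloor$. Both $\alpha$ and $I\,h(s)$ tend to $0$.

Round up the coordinates of $\alpha f^*H$ in a fixed basis of $N^1(Y)_{\mathbf R}$ made of ample divisors. This gives an ample divisor $M$ such that $M-\alpha f^*H$ is nef and stays in a bounded set. Hence $\overline{\deg}\,M=O(\alpha+\varepsilon)$.

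Let $G$ be a smooth projective compactification of $G_\nu$ mapping to $Y$. On $G$ the divisor $M$ is nef and big, with $M^l\ge\alpha^l(f^*H)^l\ge\alpha^ld$. The Riemann–Roch and Kawamata–Viehweg theorems give
$$\sum_{i=0}^l(-1)^{l-i}\binom li\,h^0\bigl(G,K_G+(i+1)M\bigr)=M^l.$$
So one of these spaces has dimension $N\ge2^{-l}\alpha^ld$. Dividing a basis by its first element, we get $g_1=1,g_2,\dots,g_N\in E_\nu$, independent over $\mathbf C$. By (ii), $\overline{\deg}\,K_G=-\varepsilon<0$. Therefore
$$\eta:=h(g_1:\dots:g_N)\le(l+1)\,\overline{\deg}\,M\longrightarrow0 .$$

As soon as $\eta<1$, *the $g_j$ are independent over $k$*. Indeed, applying $\partial_i$ to a relation $\sum c_jg_j=0$ gives
$$\sum v_i(c_j)g_j=t\sum u_i(c_j)g_j .$$
Both sums vanish, since otherwise $h(t)\le\eta$. By Lemma 1 a), the space of relations is then stable under all derivations of $k$. It is thus defined over $\mathbf C$, and so it is zero.

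Now consider the functions $g_js^i$ for $1\le j\le N$ and $0\le i\le I$. Their number is $N(I+1)\ge2^{-l}d$. Their poles on $\Gamma_\nu$ are bounded by an effective divisor of degree at most $d(\eta+I\,h(s))$. Moreover $\dim_kH^0(\Gamma_\nu,\mathcal O)\le d\varepsilon$, because $-K_Y$ has positive degree on each geometric component. So these functions span a $k$-vector space of dimension at most
$$d\,\bigl(\eta+I\,h(s)+\varepsilon\bigr)=o(d).$$
For large $\nu$ they satisfy a nontrivial relation $P(s)=0$. Choose one of minimal degree in $T$. This degree is positive by the independence of the $g_j$, and $P'(s)\ne0$ by minimality. ∎

**Proposition 2.**— *The $k$-vector space $\mathcal R$ carries an integrable connection $\nabla$ such that*
$$\partial_is=\nabla_{v_i}s-t\,\nabla_{u_i}s\qquad(s\in\mathcal R).\tag{3}$$

*Proof*: Call a derivation $D$ of $\mathcal R$ a *lift* of $v\in\mathrm{Der}_{\mathbf C}(k)$ if
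$$D(P(s))=P^v(s)+P'(s)\,Ds$$
for every $s\in\mathcal R$ and every $P$ admissible for $s$. A lift extends $v$, and it is unique by Lemma 4. A $k$-linear combination of lifts is a lift. If $D$ and $\tilde D$ lift $v$ and $w$, then
$$D\tilde D(P(s))=(P^w)^v(s)+(P')^w(s)Ds+(P')^v(s)\tilde Ds+P''(s)\,Ds\,\tilde Ds+P'(s)\,D\tilde Ds .$$
Antisymmetrizing shows that $[D,\tilde D]$ lifts $[v,w]$. By Lemma 1 a), it suffices to find lifts of the $u_i$ and $v_i$ satisfying (3).

Since $\partial_i$ kills $E_\nu$, every admissible $P$ satisfies
$$\partial_i(P(s))=P^{v_i}(s)-t\,P^{u_i}(s)+P'(s)\,\partial_is.\tag{4}$$
Taking $P$ as in Lemma 4, we find $\partial_is\in\mathcal R\oplus t\mathcal R$. So (3) defines two derivations $\nabla_{u_i}$ and $\nabla_{v_i}$ of $\mathcal R$. Comparing the coefficients of $1$ and $t$ in (4) shows that they are lifts. ∎

Give $\mathcal R\otimes_kk(t)$ the pulled-back connection, for which $\partial/\partial t$ kills $\mathcal R$. By (3), $\nabla_{\partial_i}$ is the ordinary action of $\partial_i$ on sequences.

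**Proposition 3.**— *Let $s\in\mathcal R$ be a $k(t)$-linear combination of elements of $\mathcal R\otimes_kk(t)$ killed by the $\partial_i$. Then for large $\nu$*
$$s_\nu=\sum_{j=1}^rc_j\,g_{j,\nu},$$
*where $r$ and the $c_j\in\bar k$ do not depend on $\nu$, and where $g_{j,\nu}\in\bar E$ and $h(g_{j,\nu})\to0$.*

*Proof*: Let $W$ be the common kernel of the $\partial_i$ in $\mathcal R\otimes_kk(t)$. It is an $E$-vector space. If a derivation $D$ of $k(t)$ extends one of $E$, then $[D,\partial_i]$ kills $E$, so $\nabla_D$ preserves $W$ by integrability. Thus $W$ inherits a connection over $E$.

The map $W\otimes_Ek(t)\to\mathcal R\otimes_kk(t)$ is horizontal and injective. Its image is stable under $\partial/\partial t$, so it equals $\mathcal R_0\otimes_kk(t)$ for some $\nabla$-stable subspace $\mathcal R_0\subset\mathcal R$. By hypothesis $s\in\mathcal R_0$.

So $W$ and $\mathcal R_0$ have the same pull-back to the generic point of $B\times\mathbf P^1$. Along the generic chain we obtain horizontal isomorphisms
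$$x_0^*W\cong b_1^*\mathcal R_0\cong x_1^*W\cong\dots\cong b_m^*\mathcal R_0$$
over $\mathbf C(V_m)$. Consequently $b_m^*s$ is a finite $\mathbf C(V_m)$-linear combination of elements of $b_m^*\mathcal R_0$ which are horizontal along the fibres of $x_0$.

For $m$ large, $(x_0,b_m):V_m\to F\times B$ is dominant by (i). In a general fibre of $x_0$, choose a subvariety $B_1$, dominant and generically finite over $B$, on which the finitely many rational coefficients involved are defined. Restricting to $B_1$ gives $s=\sum c_jg_j$, with $c_j\in\bar k$ and $g_j$ horizontal in $\bar k\otimes_k\mathcal R$.

Each $g_j$ defines a sequence in $\Lambda$ whose height tends to $0$. By (3) this sequence is killed by the $\partial_i$, so its terms lie in $\bar E$ for large $\nu$. ∎

## 5. The nonlinear case

Fix a positive multiple $A$ of $-K_Y$ such that $A$ and $T_Y\otimes A$ are globally generated. For each $\nu$ choose sections $\sigma_0$ of $A$ and $\theta_1,\dots,\theta_n$ of $T_Y\otimes A$ such that the $w_a=\theta_a/\sigma_0$ form a basis of $T_Y\otimes E_\nu$. Each $\xi\in\Omega^1_X\otimes k(t)$ gives $n$ sequences $\langle f_\nu^*\xi,w_a\rangle\in L_\nu$, and this construction commutes with the $\partial_i$.

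If $\xi\in H^0(\mathbf P^1_k,e^*\Omega^1_X)$, these functions are quotients of two sections of $A$ on $\Gamma_\nu$, so the sequences belong to $\mathcal R$. By (3), the $\xi$ for which they belong to $\mathcal R\otimes_kk(t)$ form a subspace stable under the $\partial_i$. By Lemma 1 b), this is the whole space. Finally, for $\xi\in\Omega^1_X\otimes E$ the sequences are killed by the $\partial_i$.

Proposition 3 therefore applies to the sequences attached to a nonzero $\xi\in H^0(\mathbf P^1_k,e^*\Omega^1_X)$. For large $\nu$ it gives
$$f_\nu^*\xi=\sum_{j=1}^rc_j\,\omega_j,\qquad\omega_j\in\Omega^1_Y\otimes\bar E,\qquad h(\langle\omega_j,w_a\rangle)\to0.\tag{5}$$
The $c_j\in\bar k$ do not depend on $\nu$, and we may take them linearly independent over $\mathbf C$.

The $\omega_j$ are rational sections of the pull-back of $\Omega^1_Y$ to a finite cover of $\Gamma_\nu$. Let $\Pi$ be the smallest effective divisor bounding their poles. We claim that
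$$\overline{\deg}\,\Pi=O(\varepsilon^2).\tag{6}$$

Choose a general $\theta\in H^0(Y,T_Y\otimes A)$, then a general $\sigma\in H^0(Y,A)$. By global generation, $\sigma$ and the $\langle\omega_j,\theta\rangle$ have no common zero as sections of $A(\Pi)$. So the functions $g_j=\langle\omega_j,\theta/\sigma\rangle\in\bar E$ satisfy
$$\eta:=h(1:g_1:\dots:g_r)=\overline{\deg}\,A+\overline{\deg}\,\Pi .$$
By Cramer's rule, the coordinates of $\theta/\sigma$ in the basis $(w_a)$ have height $O(\varepsilon)$. Hence $\eta\to0$ by (5).

On the other hand, $\sum c_jg_j=\langle f^*\xi,\theta\rangle/\sigma$ has height at most $\overline{\deg}\,A$. Lemma 3 gives $\overline{\deg}\,\Pi\le\gamma\eta^2$. For large $\nu$ it follows that $\eta\le2\,\overline{\deg}\,A=O(\varepsilon)$, which proves (6).

Now let $\xi$ run through a basis of $H^0(\mathbf P^1_k,e^*\Omega^1_X)$. The $\Lambda$-span of all the resulting forms $\omega_j$ contains the $f^*\xi$ and is stable under the $\partial_i$. By Lemma 1 b) and (ii), it is all of $\Omega^1_Y\otimes\Lambda$. So $n$ of these forms have a nonzero exterior product.

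This product is a rational section of the pull-back of $K_Y$, and by (6) its polar divisor has $\overline{\deg}=O(\varepsilon^2)$. Since $\overline{\deg}\,K_Y=-\varepsilon$, we get $\varepsilon=O(\varepsilon^2)$. This is impossible, as $\varepsilon$ is positive and tends to $0$. Thus *the components of $\mathcal C_x$ are linear*.

## 6. The linear case

Here we adapt the method used by Hwang and Mok [HM2] for $p=0$. For endomorphisms in Picard number $1$, this case is due to Hwang and Nakayama [HN].

Put $l=p+1$, and let $\pi:\bar X'\to X$ be the finite normal cover given by the Stein factorization of the universal family. Since $\mathcal C_x$ is a union of linear spaces, [Ar, Theorem 3.1] provides a dense open subset $X'\subset\bar X'$ and a $\mathbf P^l$-bundle $\varphi:X'\to S$ whose lines are the general curves of the family.

The map $\pi$ is étale along a general line, so its ramification divisor misses the general fibre. Shrinking $S$, we may assume that $S$ is smooth and that $\pi$ is étale on $X'$. At a general point $x$, the fibres of $\varphi$ define $\deg\pi$ distinct subspaces of $T_xX$, one for each component of $\mathcal C_x$. We must prove that $\deg\pi=1$. Assume the contrary, and let $f$ be one of the $f_\nu$.

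a) *The inverse images of these subspaces under $df$ lie in a closed subset $\mathcal W\subset\mathrm{Gr}(l,T_Y)$ of dimension $n$, independent of $f$.*

They are tangent to the components $Z$ of the general fibres of $X'\times_XY\to S$. Such a $Z$ is a projective manifold, with an unramified map $\iota:Z\to Y$ whose normal bundle $N$ is trivial. In particular $-K_Z=\iota^*(-K_Y)$ is ample.

Fano manifolds of dimension $l$ are bounded [KMM]. So the pairs $(Z,\iota)$ with $\iota$ unramified, $K_Z=\iota^*K_Y$ and $h^0(N)\le n-l$ are parametrized by finitely many varieties. The bound on $h^0(N)$ shows that the images $\iota(Z)$ depend on at most $n-l$ parameters. Their tangent spaces give $\mathcal W$.

Fix a divisor $\Sigma\subset Y$ outside which $\mathcal W\to Y$ is a finite étale cover.

b) The manifold $X$ is rationally connected, hence simply connected. So $\pi$ is ramified, with index $m\ge2$, along a prime divisor $\Delta'$ disjoint from $X'$. Put $\Delta=\pi(\Delta')$. We show that *$f^*\Delta$ takes only finitely many values*.

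Since $\varphi$ is proper and the valuation of $\Delta'$ has no centre on $X'$, this valuation is nontrivial on $\mathbf C(S)$. So some nonzero $z\in\mathbf C(S)$ vanishes along $\Delta'$.

At a general point of $\Delta$, choose coordinates such that $\Delta=\{x_1=0\}$ and $(x_1^{1/m},x_2,\dots,x_n)$ are coordinates on $\bar X'$. The tangent space to the fibres of $\varphi$, viewed in the Grassmannian of $T_X(-\log\Delta)$, is a holomorphic function of these last coordinates. Two determinations of $x_1^{1/m}$ thus give two distinct subspaces at distance $O(|x_1|^{1/m})$.

Let $R$ be a component of $f^*\Delta$, with multiplicity $\mu$. Near a general point $y\in R$ we can write $f=(y_1^\mu,y_2,\dots,y_n)$, and $df$ identifies $T_Y(-\log R)$ with $f^*T_X(-\log\Delta)$. We obtain two distinct branches of $\mathcal W$ whose distance in the Grassmannian of $T_Y(-\log R)$ is
$$O(|y_1|^{\mu/m}).\tag{7}$$

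Suppose that $R\not\subset\Sigma$. Then these branches are subbundles of $T_Y$ near $y$, with distinct fibres at $y$. Each kills a determination of $z$, which is a positive power of $y_1$ times an invertible holomorphic function of $(y_1^{\mu/m},y_2,\dots,y_n)$. So both are tangent to $R$, and are subbundles of $T_Y(-\log R)$. By (7) their fibres at $y$ coincide, a contradiction.

Thus $R$ is one of the finitely many components of $\Sigma$. Along each of them, distinct branches of $\mathcal W$ are given by distinct Puiseux series, whose orders of contact do not depend on $f$. So (7) bounds $\mu$, which proves our assertion.

c) By b), there is a constant $\gamma>0$ such that $-\gamma K_Y-f_\nu^*\Delta$ is ample for all $\nu$. Then
$$\deg f_\nu\le f_\nu^*\Delta\cdot(f_\nu^*H)^{n-1}\le\frac\gamma\nu\,(f_\nu^*H)^n=\frac{\gamma H^n}{\nu}\deg f_\nu ,$$
which fails for large $\nu$. Hence $\deg\pi=1$, and Proposition 1 is proved. ∎

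## 7. Other manifolds

By a well-known reduction, the theorem settles the case of all manifolds with Picard number $1$. The following statement contains the theorem of [B] on hypersurfaces in dimension $\ge3$.

**Proposition 4.**— *A projective manifold $X$ with Picard number $1$ and an endomorphism $f$ of degree $>1$ is a projective space or an étale quotient of an abelian variety.*

*Proof*: We may assume $n\ge2$. Write $f^*H\equiv qH$ with $q>1$. The ramification divisor is numerically $(1-q)K_X$. So either $X$ is Fano and the theorem applies, or $K_X\equiv0$ and $f$ is étale. In the second case $f^*c_2=c_2$, so $q^{n-2}\,c_2\cdot H^{n-2}=q^n\,c_2\cdot H^{n-2}$. Thus $c_1=0$ and $c_2\cdot H^{n-2}=0$. By Yau's theorem $X$ has a flat Kähler metric, hence is an étale quotient of an abelian variety. ∎

For higher Picard number, the natural hypothesis is that $f$ be *int-amplified*, meaning that $f^*H-H$ is ample for some ample $H$.

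**Proposition 5.**— *Let $X$ be a Fano manifold with an int-amplified endomorphism $f$. Then the general curves of any minimal family on $X$ are the lines of a projective bundle structure on a dense open subset of $X$.*

*Proof*: For some $a>1$ the class $f^*H-aH$ is ample. Then so is $(f^j)^*H-a^jH$ for all $j\ge1$, and Proposition 1 applies to suitable iterates of $f$. ∎

A question of Fakhruddin [F] suggests that such an $X$ is toric, which we do not prove. Nor do we obtain assertion b) of the theorem when $Y$ is not Fano, as the conjecture of [A] predicts: the ampleness of $-K_Y$ is used both in Section 5 and in Section 6.
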